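\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\def\kk{{\mathbf k}}
\def\oo{{\mathfrak o}}
\def\cO{{\mathcal O}}
\def\C{{\mathcal C}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\cL{{\mathcal L}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\e{\varepsilon}
\def\wt{\widetilde}
\def\Def{\operatorname{Def}}
\def\Spec{\operatorname{Spec}}

\title[Deformation spaces and rigid birational models]{Deformation spaces of smooth projective varieties and rigid birational models}
\author{Claude}
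\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, starting from dimension three, the deformation space of a smooth projective variety can be prescribed exactly by blowing up points and curves.
A fiber of any smooth projective family over a finitely generated ring has an iterated blowup whose universal deformation space is the formal neighborhood of the corresponding point of the base.
This gives Murphy's law without smooth factors.
A complex analytic germ is the Kuranishi space of a projective manifold with $h^{0,2}=0$ if and only if it is the germ of a scheme of finite type over $\Qb$ at a complex point, and all such germs occur for rational threefolds.
We also obtain a birational analogue of Belyi's theorem: a complex variety of dimension at least three has an infinitesimally rigid smooth projective model if and only if it has a model over $\Qb.$
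\end{abstract}

\maketitle

\section*{Introduction}

The deformations of a compact complex manifold $X$ are parametrized by an analytic germ, the Kuranishi space, whose tangent space is $H^1(X,T_X).$
We call $X$ {\em rigid} if this germ has dimension zero, and {\em infinitesimally rigid} if $H^1(X,T_X)=0.$
A basic problem of deformation theory is to describe the germs that arise in this way.

The best known result is Vakil's Murphy's law \cite{Va}. It says that every singularity of finite type over $\ZZ$ appears on a deformation space {\em up to a smooth factor}.
The smooth factor is not controlled, so the theorem does not tell whether a given germ is a Kuranishi space. In particular, it gives no information on rigid manifolds.
Morrow and Kodaira \cite{MK} asked whether a Kuranishi space can be a nonreduced point at all. The first examples were found fifty years later by Bauer and Pignatelli \cite{BP}, and an example with ample canonical class was given in \cite{BBP}.
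These are special product-quotient constructions. To our knowledge, it has remained open which nonreduced points, and more generally which germs, do occur.

A related problem is to find out how special rigid varieties are. A rigid projective manifold is always defined over $\Qb.$
Belyi's theorem \cite{Be} is a converse for curves: any curve over $\Qb$ covers $\PP^1$ with a rigid branch locus.
Its analogues in higher dimension, due to Paranjape \cite{Pa} and Gonz\'alez-Diez \cite{GD}, also place the rigidity in an auxiliary map; see \cite{EV} for a related result.
For manifolds without additional structure, it was shown only in \cite{BC,BG} that rigid threefolds exist in every Kodaira dimension.

The purpose of this paper is to treat both problems by one construction. Let $R$ be a finitely generated ring, and let $X$ be a connected geometric fiber, of dimension at least $3,$ of a smooth projective family over $R.$
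We prove that blowing up points and smooth curves transforms $X$ into a variety $Y$ whose universal deformation space is exactly the completion of the base at the given point (Theorem \ref{main}).
The ring $R$ may be nonreduced, and the characteristic is arbitrary.

Applying this to the constant family $\PP^3_R,$ we determine all Kuranishi spaces of projective manifolds with $h^{0,2}=0$ (Theorem \ref{germs}).
We also determine all Kuranishi spaces of rigid projective manifolds: they are the spectra of the Artin local algebras defined over $\Qb$ (Corollary \ref{fat}).
Applying it to a subring of a number field, we find that every smooth projective variety over $\Qb$ of dimension at least $3$ has an infinitesimally rigid blowup.
More generally, the minimum of $h^1(Y,T_Y)$ over a birational class is the least transcendence degree of a field of definition (Theorem \ref{belyi}).
This is false in dimensions $1$ and $2.$ Since our varieties are blowups, we obtain nothing on the corresponding questions for surfaces or for varieties with ample canonical class.

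Several ingredients are well known. The encoding of equations by points and lines goes back to von Staudt and Mn\"ev \cite{Mn}; its scheme-theoretic forms are in \cite{KM,La,LV}.
Blowups were used to transfer the deformation theory of a subvariety or of a configuration to a smooth variety in \cite{LS} and \cite{AZ}.
We add two things. First, we tie an arbitrary variety to the exceptional divisor $E$ over one of its points, by means of two fibrations in curves that have $E$ as a common section. All the equations can then be written inside the projective space $E.$
Second, we remove the free parameters of the Mn\"ev construction, which are a source of the smooth factor. We specialize them to roots of unity and hold them in place by a Fermat arrangement lying in another exceptional divisor, where it creates no unwanted incidences.

Section \ref{prelim} contains the facts on deformations that we need. The configurations of lines are constructed in Section \ref{lines}. In Section \ref{fibrations} we construct the fibrations and prove the main theorem. The applications are collected in Section \ref{applications}.

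\section{Preliminaries on deformations, blowups, and configurations}\label{prelim}

\subsection{Deformation functors}

Let $\kk$ be an algebraically closed field. Put $\Lambda=\kk$ in characteristic $0,$ and let $\Lambda$ be the ring of Witt vectors of $\kk$ otherwise.
The letter $A$ denotes an Artin local $\Lambda$-algebra with residue field $\kk.$ For a smooth projective variety $Y$ over $\kk$ we denote by $\Def_Y(A)$ the set of isomorphism classes of its deformations over $A.$
Deformations over $\kk[\e],$ $\e^2=0,$ are said to be of {\em first order}. An object over $\kk[\e]$ is {\em constant} if it is obtained from $\kk$ by base change.

Throughout Sections \ref{prelim}--\ref{fibrations} we fix a finitely generated commutative ring $R$ and a homomorphism $\sigma\colon R\to\kk.$
Let $h_\sigma(A)$ be the set of ring homomorphisms $R\to A$ that lift $\sigma.$
This functor is prorepresented by the completion $\widehat R_\sigma$ of $R\otimes_{\ZZ}\Lambda$ at the kernel of the induced map to $\kk.$

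\begin{lemma}\label{retraction}
Let $\alpha\colon h_\sigma\to\Def_Y$ and $\beta\colon\Def_Y\to h_\sigma$ be morphisms of functors with $\beta\alpha=\operatorname{id}.$
Assume that every first order deformation whose image under $\beta$ is constant is trivial. Then $\alpha$ is an isomorphism.
\end{lemma}
\begin{proof}
By \cite{Sch} the functor $\Def_Y$ has a hull $\gamma\colon h_D\to\Def_Y,$ where $D$ is a complete noetherian local $\Lambda$-algebra.
The morphism $\beta\gamma$ is injective on tangent spaces, so the corresponding homomorphism $b\colon\widehat R_\sigma\to D$ is surjective.
Since $\gamma$ is smooth, $\alpha$ lifts to a homomorphism $a\colon D\to\widehat R_\sigma,$ and $ab=\operatorname{id}.$
Hence $b$ is an isomorphism. Thus $\beta\gamma$ is bijective and $\gamma$ is surjective, which implies that $\beta$ is bijective.
\end{proof}

\subsection{Deformations of blowups}

The following statement is standard (see \cite{Ho} and \cite{LS}).

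\begin{proposition}\label{blowup}
Let $\pi\colon W'\to W$ be the blowup of a smooth projective variety over $\kk$ along a smooth subvariety $Z$ of codimension at least $2.$
Then blowing up defines an isomorphism from the deformation functor of the pair $(W,Z)$ to $\Def_{W'}.$
\end{proposition}
\begin{proof}
Deformations of the pair are locally unobstructed and locally unique, and their sheaf of infinitesimal automorphisms is $\ker(T_W\to N_{Z/W}).$
The cokernel of $T_{W'}\to\pi^*T_W$ is the tautological quotient bundle on the exceptional divisor, whose derived direct image is $N_{Z/W}.$
Therefore $\mathbf R\pi_*T_{W'}=\ker(T_W\to N_{Z/W}).$
So blowing up is bijective on the spaces of infinitesimal automorphisms, of first order deformations, and of obstructions. The assertion follows by induction on the length of $A.$
\end{proof}

\begin{lemma}\label{exceptional}
Let $E\cong\PP^m,$ $m\ge2,$ be a divisor with normal bundle $\cO(-1)$ in a smooth projective variety $W$ over $\kk.$ Let $\wt W$ be a deformation of $W$ over $A.$
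Then $E$ has a unique deformation $\wt E\subset\wt W,$ and $\wt E\cong\PP^m_A.$ Any deformation $\wt\ell\subset\wt W$ of a line $\ell\subset E$ is a line in $\wt E.$
\end{lemma}
\begin{proof}
The first two assertions hold because $\cO_E(-1)$ is acyclic and $H^1(E,T_E)=0.$
The restriction of $\cO(\wt E)$ to $\wt\ell$ has degree $-1,$ so it has no nonzero sections. Hence $\wt\ell\subset\wt E,$ and a flat deformation of a line in a projective space is a line.
\end{proof}

\subsection{Configurations}

Denote by $\oo$ the strict henselization of $R$ at $\sigma,$ and by $\kappa\subset\kk$ its residue field, which is separably closed.
Every $\varphi\in h_\sigma(A)$ extends uniquely to a homomorphism $\oo\to A$ that lifts $\oo\to\kk.$ Thus any object over $\oo$ can be pulled back along $\varphi.$

A {\em point} of an $\oo$-scheme means a section, and a bar denotes reduction to $\kappa.$
Two closed subschemes of a projective $\oo$-scheme are disjoint if and only if their reductions are.
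The $\kappa$-points of a smooth $\oo$-scheme are dense in its special fiber, and all of them lift to $\oo.$
So we can choose a {\em general} point, hyperplane, and so on over $\oo,$ that is, one whose reduction lies in a given dense open set.

\begin{definition}\label{configuration}
A {\em configuration} in a smooth projective $\oo$-scheme $W$ consists of finitely many {\em marked points} and finitely many {\em marked curves}, the latter being closed, connected, and smooth over $\oo,$ such that
\begin{enumerate}
\item[1)] different marked points, and different marked curves, have different reductions;
\item[2)] if $p$ is a marked point, $C$ is a marked curve, and $\bar p\in\bar C,$ then $p\in C.$
\end{enumerate}
A {\em deformation} of the configuration over $A$ is a deformation $\wt W$ of $W_\kk$ together with deformations $\wt p,\wt C\subset\wt W$ of all $p_\kk$ and $C_\kk,$ such that $\wt p\in\wt C$ whenever $p\in C.$
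\end{definition}

Conditions 1) and 2) say that the special fiber has no incidences other than those that hold over $\oo.$ Most of the care in the next section goes into preserving them.

\section{Rings and configurations of lines}\label{lines}

\subsection{Presentations by units}

We first bring the equations of $R$ to a convenient form.

\begin{lemma}\label{presentation}
Let $y_1,\dots,y_r$ be units of $\oo.$ There is an $R$-algebra $R'$ with an $R$-homomorphism $R'\to\oo,$ such that $R'$ is \'etale over $R$ at the induced point $R'\to\kk,$ and $R'$ is the quotient of a Laurent polynomial ring $\ZZ[x_i^{\pm1}]$ by finitely many relations of the forms
\[
\mathrm{(a)}\ \ x_i=1,\qquad \mathrm{(b)}\ \ x_j=x_i-1,\qquad \mathrm{(c)}\ \ x_ix_j=x_k.
\]
Moreover, the finite set of generators is divided into blocks so that the following hold.
\begin{enumerate}
\item[1)] One block, called the input block, consists of $r$ generators with images $y_1,\dots,y_r.$ They occur only in relations {\rm (c)}, and only as the first factor $x_i.$
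\item[2)] The two generators of each relation {\rm (b)} form a block, and different relations {\rm (b)} give different blocks. Every other block is a single generator.
\item[3)] The generators of a relation {\rm (c)} lie in three different blocks, and two relations {\rm (c)} have at most one block in common.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an \'etale $R$-algebra $R_1\to\oo$ whose image contains all $y_l,$ and a finite set of ring generators of $R_1$ that includes preimages of the $y_l.$
Replacing a generator $z$ by $z+1$ when necessary, we may assume that all generators map to units of $\oo.$ We invert them.
Each defining relation can now be written as
\begin{equation}\label{sums}
\mu_1+\dots+\mu_a=\nu_1+\dots+\nu_b,
\end{equation}
where the terms are products of generators. Repeated terms and empty sums are allowed.

Choose a root of unity $t\in\oo,$ of order $d$ invertible in $\kappa,$ for which all partial sums $t+\mu_1+\dots+\mu_i$ and $t+\nu_1+\dots+\nu_j$ of all relations are units. This excludes only finitely many values of $\bar t.$
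Let $R'$ be obtained from $R_1[t]/(t^d-1)$ by inverting these sums.
Introduce generators for $1,$ for the powers of $t,$ for the partial products of all the terms, and for the partial sums.
A step $u'=u+\mu$ is expressed with two more generators $w,w'$ by
\[
w\mu=u,\qquad w'\mu=u',\qquad w=w'-1.
\]
The relation $t^d=1$ and the relations (\ref{sums}), with $t$ added to both sides, become equalities between generators.
We express an equality $x=x'$ by a {\em tie}, that is, by the two relations $xe=x'$ and $e=1$ with a new generator $e.$
All new generators are units of $R'$ that are determined by the old ones. So we have a presentation of $R'$ with relations (a), (b), (c), in which the two generators of each relation (b) are different.

Now replace every occurrence of a generator $x$ in these relations by a new generator $x',$ and add a tie $xe=x'.$
Finally, for the generator $x$ that represents $y_l,$ add an input generator $x^\flat$ and a tie $x^\flat e=x.$
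Define the blocks by 1) and 2). The old relations now involve pairwise disjoint sets of blocks, and a tie meets each of them in at most one block.
Each tie has its own generator $e,$ and no two ties join the same pair of blocks. This gives 3).
\end{proof}

\subsection{Two configurations in a projective space}

In this subsection all marked curves are lines.

\begin{proposition}\label{mnev}
Let $m\ge2.$ Let $S$ be a finite set of points of $\PP^m_\oo$ with different reductions, and let $B\subsetneq\PP^m_\kappa$ be a closed subset.
Then there are configurations $\C$ and $\C'$ in $\PP^m_\oo,$ a plane $\Pi,$ and a finite set $T$ of points that are marked in both configurations and have reductions outside $B,$ with the following properties.
\begin{enumerate}
\item[1)] The points of $S$ are marked in $\C$ and are disjoint from the lines of $\C'.$ In each configuration, every marked point lies on a marked line, and two marked lines that are not both contained in $\Pi$ are either disjoint or meet at a marked point.
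\item[2)] To a deformation $\wt\C$ of $\C$ over $A$ one can assign an element $\beta(\wt\C)\in h_\sigma(A),$ which depends only on the isomorphism class of $\wt\C$ and is functorial in $A.$ If $\wt\C$ is the pullback of $\C$ along $\varphi\in h_\sigma(A),$ then $\beta(\wt\C)=\varphi.$
\item[3)] Let $\wt\C$ and $\wt\C'$ be first order deformations inside $\PP^m_{\kk[\e]}$ that induce the same deformations of the points of $T.$ If $\beta(\wt\C)$ is constant, then there is a projective transformation, equal to the identity modulo $\e,$ that makes both $\wt\C$ and $\wt\C'$ constant.
\end{enumerate}
\end{proposition}

\begin{proof}
{\em Step 1. Projection to a line.}
Put $S_m=S.$ Suppose that $j\ge2$ and that we have a set $S_j$ of points with different reductions in a linear subspace $\PP^j.$
Choose general points $o_j,o_j'\in\PP^j,$ and then a general hyperplane $\PP^{j-1}\subset\PP^j.$
Mark the lines $o_jo_j',$ $o_ja,$ and $o_j'a$ for all $a\in S_j,$ and let $S_{j-1}$ be the set of their intersection points with $\PP^{j-1}.$
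Mark $o_j,$ $o_j',$ and the points of $S_j$ and $S_{j-1}.$
The points of $S_{j-1}$ have different reductions. For $j\ge3$ the lines $o_ja$ and $o_j'b$ are disjoint when $a\ne b.$

In this way we arrive at a plane $\Pi=\PP^2$ and a line $L_1=\PP^1.$ Choose two general points of $L_1.$
Together with $o_2$ and $o_2'$ they define coordinates $(u:v:w)$ on $\Pi,$ in which
\[
P_0:=o_2=(0:0:1),\qquad P_v:=o_2'=(0:1:0),
\]
and the two chosen points are $P_u=(1:0:0)$ and $P_1=(1:1:1).$ We call these four points the {\em frame}. Since all choices were general, their reductions lie outside $B.$
The lines
\[
L_0=\{v=0\},\quad L_1=\{v=w\},\quad L_\infty=\{w=0\},\quad L_\times=\{u=0\}
\]
will be called {\em basic}. We write points on them as
\[
[x]_0=(x:0:1),\quad [x]_1=(x:1:1),\quad \delta(x)=(x:1:0),\quad \rho(x)=(0:1:1-x).
\]
Let $\ell(x,y)$ be the line $u=xw+(y-x)v,$ which joins $[x]_0$ and $[y]_1.$ Then
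\begin{equation}\label{staudt}
\ell(x,y)\cap L_\infty=\delta(y-x),\qquad \ell(x,y)\cap L_\times=\rho(y/x),
\end{equation}
where the second formula requires $x$ to be a unit. Note that $P_v=\delta(0)=\rho(1)$ and $P_0=[0]_0.$

Mark the frame, the basic lines, the line $\ell(1,1),$ and the point $[1]_0.$ By the generality of the choices, the objects marked so far form a configuration.
The set $S_1$ consists of $[0]_1=\rho(0)$ and of points $[y_1]_1,\dots,[y_r]_1$ with $\bar y_l\ne0,1.$
The only marked points of $\Pi$ outside the basic lines are those of $S_2.$ They have the form $(\xi:\eta:1)$ with
\begin{equation}\label{general}
\bar\xi,\ \bar\eta,\ \bar\xi/\bar\eta\ \notin\{0,1\}.
\end{equation}

\smallskip
{\em Step 2. The equations.}
Apply Lemma \ref{presentation} to $y_1,\dots,y_r,$ and denote the images of the generators in $\oo$ again by $x_i.$
Attach a parameter to each block other than the input block. Let $s_i$ be the parameter of the block of $x_i,$ and put $s_i=1$ for the input block. The parameters will be given values in $\oo^*.$

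For each generator, mark $[s_i]_0$ and $[s_ix_i]_1.$ For the input generators these points are already marked. Then mark the following objects for each relation.
\begin{enumerate}
\item[(a)] For $x_i=1,$ the line $\ell(s_i,s_i).$
\item[(b)] For $x_j=x_i-1,$ the point $\delta(s_ix_j)$ and the lines $\ell(s_i,s_ix_i)$ and $\ell(0,s_ix_j),$ which pass through it. Recall that $s_i=s_j$ here.
\item[(c)] For $x_ix_j=x_k,$ put $q=x_js_js_k/s_i.$ Mark $[q]_0,$ $[q]_1,$ and $\ell(q,q).$ Mark also
\[
\begin{array}{lll}
\text{the point }\rho(s_jx_j/s_i)&\text{and the lines }\ell(s_i,s_jx_j),&\ell(s_k,q),\\[2pt]
\text{the point }\rho(s_ix_i/s_j)&\text{and the lines }\ell(s_j,s_ix_i),&\ell(q,s_kx_k).
\end{array}
\]
By (\ref{staudt}), the two lines in each row pass through the point in that row.
\end{enumerate}

We claim that the result is a configuration whenever the reductions of the parameters lie in a certain dense open subset of the torus.
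Definition \ref{configuration} amounts to finitely many inequalities between reductions. So it is enough to check them when the parameters are independent variables over $\kappa.$

The coordinate of each new point is a nonzero scalar times a nonconstant Laurent monomial. Hence a new point differs from the old points, and lies on no old line except its own basic line.
The monomials that occur on $L_0$ and $L_1$ are the $s_i$ and the $s_js_k/s_i.$ On $L_\times$ they are the $(s_j/s_i)^{\pm1},$ and on $L_\infty$ they are the parameters of the relations (b).
By Lemma \ref{presentation}, two new points on one basic line have the same monomial only when they are $[s_ix_i]_1$ and $[s_ix_j]_1$ for a relation (b). These differ, because $x_i-x_j=1.$ Thus all marked points have different reductions.

A new line meets each basic line in one point. This point is marked, and the incidence holds over $\oo,$ with two exceptions.
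The line $\ell(s_i,s_ix_i)$ of a relation (b) meets $L_\times$ at $\rho(x_i).$ Here $\bar x_i$ is a scalar different from $0$ and $1,$ so the reduction of this point is not the reduction of a marked point.
Each of the four lines in the table joins points with two different monomials. It meets $L_\infty$ at a point whose coordinate is a binomial, and the same conclusion holds.
Next, the reduction of a point $(\xi:\eta:1)\in S_2$ lies on the reduction of $\ell(x,y)$ if and only if $\bar\xi=(1-\bar\eta)\bar x+\bar\eta\bar y.$
By (\ref{general}) this fails for every new line: if the right hand side is not zero, it involves a nonconstant monomial.
This proves condition 2) of the definition. Every marked line contains two marked points, so different lines have different reductions. The claim follows.

\smallskip
{\em Step 3. The Fermat arrangement.}
Since $\bar P_0\notin B,$ we may shrink the open set of parameters so that the reduction of $[s]_0$ lies outside $B$ for every parameter $s.$
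Let $N$ be a prime different from the characteristic, and let $\mu_N\subset\oo^*$ be the group of $N$-th roots of unity.
A nonzero polynomial of degree less than $N$ cannot vanish on a product of sets with $N$ elements. So for large $N$ we can give all parameters admissible values in $\mu_N.$ This defines $\C.$
By (\ref{general}) we may also assume that, for each point of $S_2,$ none of $\bar\xi,$ $\bar\eta,$ $\bar\xi/\bar\eta$ is an $N$-th root of unity.

Let $T$ consist of the frame and of the points $[s]_0$ for all parameters $s.$ The configuration $\C'$ lies in $\Pi.$ Its lines are
\[
u=\zeta w,\qquad v=\zeta w,\qquad u=\zeta v,\qquad \zeta\in\mu_N,
\]
and its points are those of $T$ and all $(\zeta:\zeta':1)$ with $\zeta,\zeta'\in\mu_N.$ It is a configuration because reduction is injective on $\mu_N.$
The points of $S$ are disjoint from its lines: for $m\ge3$ they are disjoint from $\Pi,$ and for $m=2$ this follows from the choice of $N.$ Thus 1) holds.

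\smallskip
{\em Step 4. The map $\beta.$}
Let $\wt\C$ be a deformation of $\C$ in $\PP^m_A.$ The plane spanned by $\wt P_0,\wt P_u,\wt P_v$ contains the deformation of $[1]_0,$ hence that of $\ell(1,1),$ and hence $\wt P_1.$
So the deformed frame defines coordinates on this plane, and in these coordinates the deformed basic lines have the same equations as before.
Let $\wt s_i$ and $\wt b_i$ be the coordinates of the deformations of $[s_i]_0$ and $[s_ix_i]_1,$ and put $\wt x_i=\wt b_i/\wt s_i\in A^*.$ For the input generators $\wt s_i=1.$

Now we use (\ref{staudt}) over $A.$ A marked line through $\wt P_v$ has the same coordinate on $L_0$ and on $L_1.$
So a relation (a) gives $\wt b_i=\wt s_i,$ and in a relation (c) the deformations of $[q]_0$ and $[q]_1$ have a common coordinate $\wt q.$
A relation (b) gives $\wt b_i-\wt s_i=\wt b_j.$ A relation (c) gives
\begin{equation}\label{product}
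\wt b_j/\wt s_i=\wt q/\wt s_k,\qquad \wt b_i/\wt s_j=\wt b_k/\wt q,
\end{equation}
and the product of these equalities is $\wt x_i\wt x_j=\wt x_k.$
Therefore $x_i\mapsto\wt x_i$ is a homomorphism $R'\to A.$ We define $\beta(\wt\C)$ as its composition with $R\to R'.$ Property 2) is clear.

\smallskip
{\em Step 5. Rigidity.}
Let $\wt\C$ and $\wt\C'$ be as in 3). After a projective transformation the frame is constant.
The three lines of $\wt\C'$ through $P_1$ are then constant. Every other line of $\wt\C'$ joins a point of the frame to a marked point on one of these three, so it lies in $\Pi.$
Thus the lines of $\wt\C'$ have the form
\[
u=\zeta(1+\e a(\zeta))w,\qquad v=\zeta(1+\e b(\zeta))w,\qquad u=\zeta(1+\e c(\zeta))v,
\]
with $a(1)=b(1)=c(1)=0.$ The marked point $(\zeta:\zeta':1)$ gives $a(\zeta)-b(\zeta')=c(\zeta/\zeta').$
It follows that $a=b=c$ is a homomorphism from $\mu_N$ to the additive group of $\kk,$ so it is zero.
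For a parameter $s,$ the deformation of $[s]_0\in T$ lies on $L_0$ and on the line $u=sw.$ Hence all $\wt s_i$ are constant, and $\wt\C'$ is constant.

Since $\beta(\wt\C)$ is constant and $R'$ is \'etale over $R$ at our point, all $\wt x_i$ are constant.
So all $\wt b_i$ are constant, and by (\ref{product}) so are all $\wt q.$ Therefore the points of $S_1,$ and all the objects marked in Step 2, are constant.
A point of $S_2$ is the intersection of two lines that join $P_0$ and $P_v$ to points of $S_1.$ Thus all marked points and lines of $\Pi$ are constant.

Assume that $j\ge3$ and that the marked points of $\PP^{j-1}$ are constant. The line through $\wt o_j$ and $\wt o_j'$ passes through a point of $S_{j-1},$ which we represent by a constant vector $z.$
We can then represent $\wt o_j$ and $\wt o_j'$ by vectors $o+\e o_1$ and $o+\e o_1+z.$
Apply a linear transformation $1+\e M,$ where $M$ vanishes on the subspace corresponding to $\PP^{j-1}$ and $Mo=-o_1.$
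It fixes $\PP^{j-1}$ pointwise and makes $\wt o_j$ and $\wt o_j'$ constant. The lines that join them to the points of $S_{j-1}$ become constant, and so do the points of $S_j.$
Induction on $j$ completes the proof.
\end{proof}

\section{Fibrations in curves and blowups with prescribed deformations}\label{fibrations}

Let $\X$ be a smooth projective scheme over $R$ such that $X=\X\otimes_R\kk$ is connected of dimension $n\ge3.$ Put $m=n-1.$

\subsection{Two fibrations with a common section}

\begin{proposition}\label{retractions}
There are a blowup $W$ of $\X_\oo$ in finitely many disjoint points, two of its exceptional divisors $E$ and $E',$ two retractions $f_1,f_2\colon W\to E,$ and a finite set $\Sigma$ of points of $W$ disjoint from the exceptional divisors, with the following properties. Denote by $C_j(x)$ the fiber of $f_j$ through $x\in\Sigma.$
\begin{enumerate}
\item[1)] The map $f_1$ induces an isomorphism $E'\to E,$ and its general fiber is a smooth connected curve. All $C_j(x)$ are smooth connected curves. They are pairwise disjoint, except that $C_1(x)$ and $C_2(x)$ meet exactly at $x,$ where their reductions have different tangents. The curves $C_2(x)$ are disjoint from $E'.$
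\item[2)] If all $C_j(x)_\kk$ deform inside a first order deformation $\wt W$ of $W_\kk,$ then $f_1$ and $f_2$ extend to morphisms $\wt W\to E_{\kk[\e]}.$
\item[3)] Let $\wt F\colon\wt W\to(E\times E)_{\kk[\e]}$ be a first order deformation of $F=(f_1,f_2)$ over $\kk.$ If every $x\in\Sigma$ has a deformation $\wt x\in\wt W$ for which $\wt F(\wt x)$ is constant, then the deformation $(\wt W,\wt F)$ is trivial.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\pi\colon X'\to\X_\oo$ be the blowup of one point, with exceptional divisor $E.$ Put $\cL=\pi^*\M(-E),$ where $\M$ is a sufficiently high power of an ample line bundle.
Then $\cL$ is very ample, $\cL|_E=\cO(1),$ and
\begin{equation}\label{vanishing}
H^1(X'_\kappa,\cL)=0,\qquad H^i(X'_\kappa,\cL^{-i})=0\quad\text{for}\quad 1\le i\le n-1.
\end{equation}
The second vanishing follows from Serre duality and Serre vanishing on $\X_\kappa,$ because $\mathbf R\pi_*\cO(iE)=\cO$ for these $i.$ The first one shows that sections of $\cL$ lift from $\kappa$ to $\oo.$

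Choose two general $n$-tuples $V_1,V_2$ of sections of $\cL.$ By Bertini's theorem their zero schemes $Z_1,Z_2$ are nonempty, finite, and \'etale over $\oo,$ so they are unions of points. They are disjoint from each other and from $E.$
Let $W$ be the blowup of $X'$ in $Z_1\cup Z_2.$ The tuple $V_j$ defines a morphism $f_j\colon W\to\PP^m$ with smooth general fiber.
It is an isomorphism on $E$ and on each exceptional divisor over $Z_j,$ and it contracts the remaining exceptional divisors to points.
We identify its target with $E,$ so that $f_j$ becomes a retraction. Let $E'$ be one of the exceptional divisors over $Z_1.$

From now on we work in the special fiber. For a subscheme $\xi\subset X'$ of length two, the $n$-tuples whose restriction to $\xi$ has rank at most one form a subvariety of codimension $n-1.$
All such $\xi$ form a family of dimension $2n,$ and the nonreduced ones form a family of dimension $2n-1.$
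So, for general $V_1$ and $V_2,$ the subschemes on which both tuples have rank at most one form a family of dimension at most $2,$ and the nonreduced ones among them form a family of dimension at most $1.$
Since $n\ge3,$ it follows that $F$ is generically injective, and that it is unramified in codimension one on $X'\setminus(Z_1\cup Z_2).$

Let $z\in Z_1,$ and let $[v]$ be a point of the exceptional divisor over $z.$ The kernel of $df_1$ at $[v]$ is a line that maps onto $\kappa v\subset T_zX'.$
The tuple $V_1$ has rank at most one on every $\xi$ supported at $z,$ and these $\xi$ form a family of dimension $m\ge2.$ Hence $df_2(v)\ne0$ for general $v.$
The same applies to $Z_2.$ Thus $F$ is unramified in codimension one on the whole of $W.$ Consequently the sheaf
\[
\N=\operatorname{coker}(dF\colon T_W\to F^*T_{E\times E})
\]
has projective dimension at most one and is locally free in codimension one. So it is torsion free.

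The morphism $f_j$ factors through a morphism $g_j$ from the blowup of $X'$ in $Z_j$ to $E.$ The fibers of $g_j$ are curves cut out in $X'$ by $n-1$ sections of $\cL.$ In particular, $g_j$ is flat.
By (\ref{vanishing}) and the Koszul resolution, $h^0(\cO_C)=1$ for every fiber $C.$
Therefore $f_{j*}\cO_W=\cO_E,$ and $R^1f_{j*}\cO_W=R^1g_{j*}\cO$ is a vector bundle with fibers $H^1(C,\cO_C).$ As $H^1(E,T_E)=0,$ the Leray spectral sequence gives an injection
\[
H^1(W,f_j^*T_E)\hookrightarrow H^0(E,\,T_E\otimes R^1f_{j*}\cO_W).
\]

A nonzero section of a torsion free sheaf does not vanish at a general point. So we can choose finitely many general points $x,$ one after another, for which the maps
\begin{equation}\label{injective}
H^0(W,\N)\to\bigoplus_{x}\N|_x,\qquad
H^1(W,f_j^*T_E)\to\bigoplus_{x}H^1(C_j(x),f_j^*T_E),\quad j=1,2,
\end{equation}
are injective. Let $\Sigma$ consist of lifts of these points to $\oo.$
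The images under $f_j$ of the curves chosen before $x$ are proper closed subsets of $E,$ because $m\ge2.$ Hence the new curves are disjoint from the old ones.
A general fiber of $f_1$ misses the divisors over $Z_2,$ and vice versa. Since $F$ is generically injective and generically unramified, we obtain 1).

Let $\theta\in H^1(W_\kk,T_W)$ be the class of $\wt W.$ The obstruction to extending $f_j$ is the class $df_j(\theta)\in H^1(W_\kk,f_j^*T_E).$
The restriction of $f_j^*T_E$ to $C_j(x)$ is the normal bundle of this curve, and the restriction of $df_j(\theta)$ is the obstruction to deforming the curve in $\wt W.$ So 2) follows from (\ref{injective}).

Finally, in a local trivialization of $\wt W$ the map $\wt F$ is given by a local section of $F^*T_{E\times E}.$ A change of trivialization changes it by a section of $T_W.$ So these sections glue to an element $\nu\in H^0(W_\kk,\N).$
If $\wt F(\wt x)$ is constant, then $\nu(x)=0.$ Under the assumption of 3) we get $\nu=0$ by (\ref{injective}).
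Hence there are local trivializations in which $\wt F$ is constant. They agree on overlaps, because $dF$ is an injective map of sheaves.
\end{proof}

\subsection{The blowup and its deformations}

Take $W$ as in Proposition \ref{retractions}. Let $S\subset E\cong\PP^m_\oo$ be the set of the points $f_j(x)=C_j(x)\cap E$ for $x\in\Sigma$ and $j=1,2.$ They have different reductions.
Let $B\subsetneq E_\kappa$ be a closed subset that contains the images under $f_1$ of the reductions of all $C_j(x),$ and such that the fibers of $f_1$ outside $B$ are smooth connected curves.
Proposition \ref{mnev} gives $\C,$ $\C',$ $\Pi,$ and $T.$ We mark in $W$ the following objects:
\begin{enumerate}
\item[(i)] the configuration $\C$ in $E;$
\item[(ii)] the configuration $\C',$ transferred to $E'$ by the isomorphism $f_1\colon E'\to E;$
\item[(iii)] the points $x\in\Sigma,$ the fibers $C_j(x),$ and the fibers $f_1^{-1}(t)$ for $t\in T.$
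\end{enumerate}

A marked fiber meets $E$ transversally at one marked point. The fiber $f_1^{-1}(t)$ meets $E'$ transversally at one marked point, and it is disjoint from all other marked fibers. The fibers $C_j(x)$ are disjoint from the lines in $E'.$
Thus we have a configuration in $W.$ Denote by $\Pi'\subset E'$ the copy of $\Pi.$
Two marked curves that do not both lie in $\Pi,$ or both in $\Pi',$ meet only at marked points and have different tangents there.

Blow up all marked points. After this, the strict transforms of the marked curves are disjoint, except for the curves on the strict transforms of $\Pi$ and $\Pi'.$
These strict transforms are smooth surfaces over $\oo,$ and our curves are smooth divisors on them.
If we blow up one such curve in the ambient scheme, the embedding of the surface lifts to the blowup, because the center is a Cartier divisor on the surface. So the remaining curves lift too.
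We blow up the curves on these two surfaces one after another, and then all the other marked curves.

Every center is smooth over $\oo$ and has codimension at least $2.$ We obtain a smooth projective $\oo$-scheme $\Y,$ and all the blowups commute with base change. Put $Y=\Y\otimes_\oo\kk.$

\begin{theorem}\label{main}
Let $R$ be a finitely generated ring, and let $\sigma\colon R\to\kk$ be a homomorphism to an algebraically closed field.
Let $\X$ be a smooth projective $R$-scheme whose fiber $X$ at $\sigma$ is connected of dimension at least $3.$
Let $Y\to X$ be the composition of blowups of points and smooth curves constructed above. Then the morphism
\[
\alpha\colon h_\sigma\longrightarrow\Def_Y,\qquad \varphi\longmapsto\Y\otimes_{\oo,\varphi}A,
\]
is an isomorphism. In other words, $Y$ has a universal deformation ring, and this ring is $\widehat R_\sigma.$
\end{theorem}
\begin{proof}
Let $\wt Y$ be a deformation of $Y$ over $A.$ By Proposition \ref{blowup} it is obtained from a deformation $\wt W$ of $W_\kk$ by blowing up deformations of the successive centers, and these data are unique up to isomorphism.

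Each one-dimensional center maps isomorphically onto a marked curve $C.$ So its deformation maps isomorphically onto a deformation $\wt C\subset\wt W.$
Let $p\in C$ be a marked point. In the blowup of the marked points, the strict transform of $C$ meets the divisor over $p$ transversally at one point.
Their deformations therefore meet in an $A$-point, which maps to $\wt p.$ Thus $\wt p\in\wt C,$ and we obtain a deformation of the configuration (i)--(iii).

By Lemma \ref{exceptional} the deformed lines are lines in $\wt E$ and $\wt E'.$ Every marked point of $\C$ or $\C'$ lies on a marked line. So we get deformations $\wt\C\subset\wt E$ and $\wt\C'\subset\wt E'.$
Put $\beta(\wt Y)=\beta(\wt\C).$ By Proposition \ref{mnev}~2) this defines a morphism $\beta\colon\Def_Y\to h_\sigma$ with $\beta\alpha=\operatorname{id}.$

By Lemma \ref{retraction} it remains to take a first order deformation $\wt Y$ with constant $\beta(\wt Y)$ and to show that it is trivial.
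All $C_j(x)$ deform in $\wt W,$ so $f_1$ and $f_2$ extend to $\wt W$ by Proposition \ref{retractions}~2).
The extensions are isomorphisms on $\wt E.$ We may therefore regard them as retractions $\wt f_j\colon\wt W\to\wt E.$

If $C$ is a marked fiber of $f_j,$ then $H^0(\wt C,\cO)=\kk[\e].$ Hence $\wt f_j$ maps $\wt C$ to one $\kk[\e]$-point of $\wt E,$ which must be the marked point of $\wt\C$ that lies on $\wt C.$
Let us transfer $\wt\C'$ to $\wt E$ by $\wt f_1.$ Applying the last remark to the fibers $f_1^{-1}(t),$ we see that $\wt\C$ and $\wt\C'$ agree at the points of $T.$
By Proposition \ref{mnev}~3) there is a trivialization $\wt E\cong E_{\kk[\e]}$ in which both configurations are constant.

For $x\in\Sigma$ the point $\wt x$ lies on the deformations of $C_1(x)$ and $C_2(x).$ So $\wt f_1(\wt x)$ and $\wt f_2(\wt x)$ are marked points of $\wt\C,$ and they are constant.
By Proposition \ref{retractions}~3) there is a trivialization of $\wt W$ in which $\wt f_1$ and $\wt f_2$ are constant.

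In this trivialization $\wt E$ and $\wt E'$ are constant by Lemma \ref{exceptional}. The marked points and lines in them are constant, because their images under $\wt f_1$ are.
The marked fibers are fibers over constant points, and each $\wt x$ is the intersection of two of them. Thus the whole configuration is constant.

Now we go up the tower of blowups. Suppose that the first several centers are constant, so that the ambient deformation is trivialized.
The next center is a curve that is not contained in the exceptional locus over $W.$ Its deformation is given by a section of its normal bundle, and this section vanishes on a dense open subset. So it is zero.
Hence all centers are constant, and $\wt Y$ is trivial.
\end{proof}

\section{Applications to rigid varieties and Kuranishi spaces}\label{applications}

In this section $\kk=\CC,$ except in Corollary \ref{murphy}. The completed local ring of the Kuranishi space of a projective manifold $Y$ is a hull of $\Def_Y.$

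\subsection{Rigid birational models}

We recall the proof of a well-known fact.

\begin{lemma}\label{descent}
If the Kuranishi space of a projective manifold $Y$ has dimension $d,$ then $Y$ is defined over a subfield of $\CC$ of transcendence degree at most $d.$
\end{lemma}
\begin{proof}
Write $Y$ as the fiber of a smooth projective family over an irreducible affine $\Qb$-variety $U$ at a point $z\in U(\CC),$ with $\dim U$ as small as possible.
Suppose that $\dim U>d.$ Then the classifying map to the Kuranishi space contracts a germ of an analytic curve through $z,$ and all fibers over this curve are isomorphic to $Y.$
Some regular function on $U$ is nonconstant on the curve, so it takes an algebraic value there.
Thus $Y$ is a fiber over a proper closed $\Qb$-subvariety of $U,$ which is a contradiction.
\end{proof}

For a complex variety $X$ denote by $\tau(X)$ the least transcendence degree of a subfield of $\CC$ over which some smooth projective variety birational to $X$ is defined.

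\begin{theorem}\label{belyi}
Let $X$ be a smooth projective complex variety of dimension at least $3.$
\begin{enumerate}
\item[1)] If $X$ is defined over a finitely generated subfield of transcendence degree $d,$ then $X$ has an iterated blowup whose Kuranishi space is smooth of dimension $d.$
\item[2)] The minimum of $h^1(Y,T_Y)$ over all smooth projective $Y$ birational to $X$ is equal to $\tau(X).$
\end{enumerate}
In particular, $X$ is birational to an infinitesimally rigid projective manifold if and only if it is birational to a variety defined over $\Qb.$
\end{theorem}
\begin{proof}
Spread $X$ out over a finitely generated ring $R\subset\CC$ with the given field of fractions, and let $\sigma$ be the inclusion.
The scheme $\Spec(R\otimes\QQ)$ is smooth of dimension $d$ at its generic point. So $\widehat R_\sigma$ is a ring of power series in $d$ variables, and 1) follows from Theorem \ref{main}.
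Part 2) follows from 1), applied to a suitable model of $X,$ and from Lemma \ref{descent}.
\end{proof}

\begin{remark}
The bound on the dimension is sharp. Curves of positive genus are not rigid.
For the blowup $Y\to X$ of a point, the map $H^1(Y,T_Y)\to H^1(X,T_X)$ is surjective. Hence $h^1(Y,T_Y)\ge4$ for every smooth projective model $Y$ of an abelian surface.
\end{remark}

\begin{corollary}\label{hosts}
Let $X$ be a smooth projective complex variety of any dimension.
\begin{enumerate}
\item[1)] There is an infinitesimally rigid projective threefold with fundamental group $\pi_1(X).$
\item[2)] The bounded derived category of coherent sheaves on $X$ embeds fully faithfully into that of a smooth projective rational variety $Y$ with unobstructed deformations. If $X$ is defined over $\Qb,$ then $Y$ can be chosen infinitesimally rigid.
\end{enumerate}
\end{corollary}
\begin{proof}
By the Lefschetz theorem, a general three-dimensional linear section of $X\times\PP^3$ has fundamental group $\pi_1(X).$ Spreading it out and specializing, we get a diffeomorphic threefold over $\Qb.$
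Blowups preserve the fundamental group, so 1) follows from Theorem \ref{belyi}.
For 2), embed $X$ in a projective space with codimension at least $3,$ apply Theorem \ref{belyi} to the blowup of this space along $X,$ and use the blowup formula of \cite{Or}.
\end{proof}

\begin{remark}
Bondal asked whether the derived category of every $X$ embeds into that of a Fano manifold (see \cite{KKLL}). Fano manifolds have unobstructed deformations, while $X$ may be arbitrarily obstructed.
Corollary \ref{hosts} shows that this difference alone does not prevent an embedding. It does not answer Bondal's question.
\end{remark}

\subsection{Murphy's law without smooth factors}

Theorem \ref{main} for $\X=\PP^n_R$ gives the following statement.

\begin{corollary}\label{murphy}
Let $\kk$ be any algebraically closed field, and let $n\ge3.$ For every finitely generated ring $R$ and every $\sigma\colon R\to\kk$ there is a smooth projective rational variety of dimension $n$ over $\kk$ with universal deformation ring $\widehat R_\sigma.$
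\end{corollary}

Over $\CC$ this leads to a complete description.

\begin{theorem}\label{germs}
For a germ $K$ of a complex analytic space the following conditions are equivalent:
\begin{enumerate}
\item $K$ is the Kuranishi space of a smooth projective rational threefold;
\item $K$ is the Kuranishi space of a projective manifold $Y$ with $H^2(Y,\cO_Y)=0;$
\item $K$ is the germ of $Z_\CC$ at a complex point, for a scheme $Z$ of finite type over $\Qb.$
\end{enumerate}
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(2) is clear.

(2)$\Rightarrow$(3). Embed $Y$ in a projective space $\PP$ so that $H^1(Y,\cO(1))=0.$ The Euler sequence gives $H^1(Y,T_\PP|_Y)=0.$
So the classifying map from the germ of the Hilbert scheme at $[Y]$ to $K$ is smooth, say of relative dimension $e.$
Choose regular functions $g=(g_1,\dots,g_e)$ on an open subscheme of the Hilbert scheme over $\QQ$ that restrict to local coordinates on the central fiber of this map.
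Together with the classifying map, they identify a neighborhood of $[Y]$ with the product of a representative of $K$ and an open set in $\CC^e.$
Take a point $c\in\Qb^{\,e}$ in this open set. Then $K$ is a germ of $Z=g^{-1}(c).$

(3)$\Rightarrow$(1). We may assume that $Z$ is affine and is defined over a number field. Let $R$ be a finitely generated ring such that $R\otimes\QQ$ is its coordinate ring.
Then $Z_\CC$ is open and closed in $\Spec(R\otimes\CC),$ and the given point defines $\sigma.$
Corollary \ref{murphy} gives a rational threefold whose Kuranishi space has the same completion as $K.$ Analytic germs with isomorphic completions are isomorphic by \cite{Ar}.
\end{proof}

For rigid manifolds the condition on $H^2(Y,\cO_Y)$ is not needed.

\begin{corollary}\label{fat}
Let $A$ be a finite dimensional local commutative $\CC$-algebra. Then $\Spec A$ is the Kuranishi space of a projective manifold if and only if $A\cong A_0\otimes_{\Qb}\CC$ for a $\Qb$-algebra $A_0.$
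In this case the manifold can be chosen to be a rational threefold.
\end{corollary}
\begin{proof}
Sufficiency follows from Theorem \ref{germs}. Conversely, a projective manifold with Kuranishi space $\Spec A$ is defined over $\Qb$ by Lemma \ref{descent}. The hull of its deformation functor commutes with extension of the base field, so $A$ is defined over $\Qb$ as well.
\end{proof}

\end{document}
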